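\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{question}{Question}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\vP}{\vec{\Phi}}
\newcommand{\vX}{\vec{\Xi}}
\newcommand{\ve}{\vec{e}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\LL}{\mathscr{L}}
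\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\Per}{\mathrm{Per}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\renewcommand{\bar}{\overline}

\begin{document}

\title{On the Sublevel Sets of the Willmore Energy in $3$-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the sublevel sets of the Willmore energy compute the topology of the space of immersions of a closed oriented surface into $\R^3$, up to an additive error in energy which does not depend on the level. Every $k$-parameter family of immersed spheres whose boundary has energy less than $E$ can be deformed, with fixed boundary, into a family of energy less than $E+8\pi k+C_0$, where $C_0$ is universal. In genus $g$ the error is $32\pi k+256\pi g+C_0$. For complete surfaces with an end of high multiplicity, the corresponding statement in homology holds with no error.
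\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed connected oriented surface of genus $g$, and let $\Imm(\Sigma,\R^3)$ be the space of its smooth immersions. The Willmore energy of an immersion $\vP$ with principal curvatures $\kappa_1,\kappa_2$ is
\[
W(\vP)=\int_{\Sigma}H^2\,d\mathrm{vol}_{\vP},\qquad H=\frac{\kappa_1+\kappa_2}{2}.
\]
Rivi\`ere asked how much of the topology of the space of immersions is seen by $W$, regarded as a quasi-Morse function (\cite{riviere}, Open Problems 6 and 7). In particular, one wants to estimate the widths
\[
\beta_\gamma=\inf_{\{\vP_t\}\simeq\gamma}\ \max_{t\in S^k}W(\vP_t),\qquad \gamma\in\pi_k(\Imm(\Sigma,\R^3)),
\]
which motivate Michelat's work \cite{michelat} on the Morse index. The topology itself is known. We use it in the following form.

\begin{theorem}[Smale \cite{smale}, Hirsch \cite{hirsch}]\label{SH}
Restriction of immersions of a surface into $\R^3$ to a closed subsurface is a Serre fibration. On a compact oriented surface with boundary, the immersions with prescribed behaviour along the boundary form a space weakly equivalent to a space of maps into $\mathrm{SO}(3)$ with prescribed boundary values.
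\end{theorem}

Suppose the surface is connected and has one boundary circle. Then each component of this space has fundamental group $\pi_3(\mathrm{SO}(3))=\Z$, generated by a loop supported in a small disc. For a disc, the space is connected if it is not empty.

Much is known about the critical points of $W$ on spheres. Bryant \cite{bryant} showed that they are inverted minimal surfaces with $n$ planar ends. After the works \cite{michelat} and \cite{hmb}, Hirsch, Kusner and M\"ader-Baumdicker \cite{hkmb} proved that the non-round ones have index $n-3$. This does not determine the sublevel sets, because $W$ fails the Palais--Smale condition and the topology also changes through bubbling. In positive genus the critical points are not classified.

Global results concern low energies. Kusner \cite{kusner} estimated the infimum of $W$ in each regular homotopy class. Kuwert and Sch\"atzle \cite{ks} proved that the Willmore flow takes spheres with $W\leq 8\pi$ to round ones. M\"ader-Baumdicker and Seidel \cite{mbs} showed that the spheres with $W\leq E$ form four components when $8\pi<E\leq 12\pi$, and raised the problem of describing the higher levels. By the theorems of Max--Banchoff \cite{mb} and Li--Yau \cite{liyau}, the two oriented round spheres cannot be joined below $16\pi$. Sublevel sets therefore contain classes which are trivial in the whole space.

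\begin{question}
How much additional energy is needed to kill such a class? Can this amount be bounded independently of the level at which the class lives?
\end{question}

We give such a bound in every degree and every genus.

\section{Main results}

If $\mathscr{S}$ is a space of immersions, we write $\mathscr{S}^E=\mathscr{S}\cap\{W<E\}$.

\begin{main}\label{A}
There is a universal constant $C_0$ with the following property. Set
\[
\Delta(k,0)=8\pi k+C_0,\qquad \Delta(k,g)=32\pi k+256\pi g+C_0\quad (g\geq1).
\]
Let $(P,Q)$ be a finite CW pair with $\dim P\leq k$, and let $E>0$. Then every continuous map $P\to\Imm(\Sigma,\R^3)$ satisfying $W<E$ on $Q$ is homotopic, relative to $Q$, to a map satisfying
\[
W<E+\Delta(k,g)\quad\text{on }P.
\]
\end{main}

Taking for $(P,Q)$ a sphere, an interval with its endpoints, or the complex carrying a relative cycle, we obtain the following. Here $\Imm=\Imm(\Sigma,\R^3)$.

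\begin{maincor}\label{B}
\begin{itemize}
\item[(1)] For all $\gamma\in\pi_k(\Imm)$ we have $\beta_\gamma\leq\Delta(k,g)$.
\item[(2)] Two regularly homotopic immersions of energy less than $E$ are joined by a regular homotopy of energy less than $E+\Delta(1,g)$.
\item[(3)] For all $E>\Delta(k,g)$, the image of $H_k(\Imm^E)\to H_k(\Imm^{E+\Delta(k+1,g)})$ is mapped isomorphically onto $H_k(\Imm)$.
\end{itemize}
\end{maincor}

\begin{remark}
The results quoted above show that the error cannot be removed. We do not claim that its slopes are optimal. The constant $C_0$ comes from finitely many fixed regular homotopies supplied by Theorem \ref{SH}, and we do not compute it. In particular, Theorem \ref{A} does not decide Kusner's conjecture that the sphere can be everted with energy $16\pi$.
\end{remark}

The error is the price of opening an end of high multiplicity and closing it again. To describe such ends, identify $\R^3$ with the imaginary quaternions $\Im\HH$, and $\C$ with $\R\oplus\R\qi$. Fix $p\in\Sigma$ and an oriented chart $w$ onto the unit disc centred at $p$. Put $z=1/w$ and $\Sigma^*=\Sigma\setminus\{p\}$. Given $m\geq1$, $r>1$ and $q\in\HH\setminus\{0\}$, let $X_m$ be the space of smooth immersions $\vP:\Sigma^*\to\R^3$ such that
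\begin{equation}\label{end}
d\vP=\bar{\lambda}\,\qj\,dz\,\lambda\quad\text{on }\{|z|>r\},\qquad \lambda=z^mq+\sum_{n<m}z^nq_n,\quad q_n\in\HH,
\end{equation}
with the $C^\infty_{\mathrm{loc}}$ topology. This is the Weierstrass representation of a complete minimal end of multiplicity $2m+1$. No condition is imposed elsewhere.

\begin{main}\label{C}
Assume that $k\leq m-3$ if $g=0$, and that $k<m/4-8g$ if $g\geq1$. Then
\[
H_k(X_m,X_m^E;\Z)=0\qquad\text{for all }E>0.
\]
\end{main}

\begin{remark}
Theorem \ref{C} is an analogue, at every energy level, of Segal's theorem on rational functions \cite{segal}. Compare also Taubes \cite{taubes} for the Yang--Mills energy, and Alarc\'on--Forstneri\v{c}--L\'arusson \cite{afl} for minimal surfaces of finite total curvature.
\end{remark}

The proof uses no information on critical points. In the spinor representation (\cite{kusnerschmitt}, \cite{kpp}), $W$ is the squared $L^2$ norm of the potential of a Dirac operator. Crane, Pinkall and Schr\"oder \cite{cps} used this to decrease $W$ by shrinking the potential. The obstructions are the zeros of the spinor and the periods. We treat the zeros by a sheaf version of Vassiliev's resolution \cite{vassiliev} (see also \cite{aumonier}), and the periods by Agrachev's duality for real quadrics \cite{agrachev}. The main new point is that the potentials for which either method fails have a codimension which grows with $m$ and does not depend on their size.

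\section{The Willmore energy as a convex function of the potential}

\subsection{The spinor representation}

Let $\omega$ be a pointwise injective $\Im\HH$-valued $1$-form, with unit normal $N$ and area form $dA$. For a real function $u$, define a right $\HH$-linear elliptic operator on $\HH$-valued functions by
\[
\DD\lambda\,dA=\omega\wedge d\lambda-\tfrac12d\omega\,\lambda+\big(h(\omega)-u\,dA\big)\lambda,\qquad h(\omega)=\tfrac12\Re(N\omega\wedge dN).
\]
Direct differentiation gives
\begin{equation}\label{green}
d(\bar{\varphi}\,\omega\lambda)=\big(\bar{\DD\varphi}\,\lambda-\bar{\varphi}\,\DD\lambda\big)\,dA.
\end{equation}
The following facts are classical.

\begin{lemma}\label{spinor}
\begin{itemize}
\item[(1)] If $\lambda$ has no zeros, then $\bar{\lambda}\omega\lambda$ is closed if and only if $\DD\lambda=0$ for some $u$. This $u$ is unique, and the local primitives satisfy $H^2d\mathrm{vol}=u^2dA$.
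\item[(2)] In a conformal chart $\zeta$, write $\omega=\bar{\nu}\,\qj\,d\zeta\,\nu$. A non-zero solution of $\DD\lambda=0$ on a connected open set satisfies $\nu\lambda=\zeta^oq'+O(|\zeta|^{o+1})$ for some integer $o\geq0$ and some $q'\in\HH\setminus\{0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{green}, $\eta=\bar\lambda\omega\lambda$ is closed exactly when $\bar\lambda\DD\lambda$ is real. Its normal is $\lambda^{-1}N\lambda$, and $N$ anticommutes with $\omega$. Hence
\[
h(\eta)=|\lambda|^2h(\omega)+\Re(\bar\lambda\,\omega\wedge d\lambda)=|\lambda|^2u\,dA.
\]
As $h(d\vP)=H\,d\mathrm{vol}$ and $d\mathrm{vol}=|\lambda|^4dA$, this proves (1).

For (2), we have $|\partial_{\bar\zeta}(\nu\lambda)|\leq C|\nu\lambda|$ locally. By Carleman's unique continuation theorem \cite{carleman}, the order of vanishing is finite. The first non-zero Taylor term is then annihilated by $\partial_{\bar\zeta}$.
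\end{proof}

Let $K=\Sigma^*\setminus\{|z|>r\}$ and fix $\vP_0\in X_m$. Extend its spinor \eqref{end} to a smooth map $\lambda_0:\Sigma^*\to\HH\setminus\{0\}$, and set $\omega=\bar{\lambda_0}^{\,-1}d\vP_0\,\lambda_0^{-1}$. Then $\omega=\qj\,dz$ outside $K$.

Let $\BB$ be the vector space of smooth pairs $b=(a,u)$ supported in $K$, where $u$ is a real function and $a$ is a trace-free endomorphism of $T\Sigma^*$, symmetric for $|\omega|^2$. The forms $\omega_a=\omega\circ e^a$ all have area form $dA$. They represent, once each, the conformal structures which are standard outside $K$. Let $\DD_b$ be the operator associated with $(\omega_a,u)$. A solution of $\DD_b\lambda=0$ is \emph{monic} if $\lambda=z^mq+O(|z|^{m-1})$.

Fix closed real $1$-forms $\theta_1,\dots,\theta_{2g}$ supported in the interior of $K$ and giving a basis of $H^1(\Sigma;\R)$. Define
\[
\Per(\lambda)=\Big(\int\theta_l\wedge\bar\lambda\omega_a\lambda\Big)_{1\leq l\leq 2g}\in\R^{6g}.
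\]
For a solution $\lambda$, the form $\bar\lambda\omega_a\lambda$ is exact if and only if $\Per(\lambda)=0$. Two injective forms inducing the same conformal structure differ pointwise by a rotation and a dilation. Therefore, up to translations,
\[
X=\{(b,\lambda):\lambda\text{ is a monic solution without zeros and }\Per(\lambda)=0\}
\]
is a union of components of $X_m$ containing $\vP_0$. Since $\vP_0$ is arbitrary, it suffices to study $X$. On this space $W=\int u^2dA$ is a convex function of $b$.

\subsection{Finite-dimensional slices}

Let $Y_j$ be the manifold of subsets $Z\subset\Sigma^*$ with $j$ elements. Consider
\[
L_{b,Z}\lambda=(\DD_b\lambda,\lambda|_Z)
\]
on the functions $\lambda$ such that $z^{1-m}\lambda$ is smooth across $p$. Near $p$, $\DD_b$ is a multiple of $\partial_{\bar z}$, so it defines an elliptic operator between bundles over $\Sigma$. We pass to Sobolev completions whenever we use the implicit function theorem.

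For $m=0$ this elliptic operator is formally self-adjoint by \eqref{green}. Raising $m$ by one raises the quaternionic index by one. Thus $L_{b,Z}$ has quaternionic index
\[
n=m-j.
\]
An element of its cokernel is represented by a solution $\varphi$ of $\DD_b\varphi=0$ on $\Sigma^*\setminus Z$ with $\varphi=O(|z|^{-m-1})$. By unique continuation and ellipticity, it is determined by the restriction of $\varphi$ to any disc.

\begin{defi}
Let $Y$ be a manifold. A set $S\subset\BB\times Y$ has \emph{codimension at least $c$} if, near each of its points, it lies in the zero set of a map to $\R^{c'}$, with $c'\geq c$, such that:
\begin{itemize}
\item the map is smooth on finite-dimensional slices;
\item its differential is onto along a fixed finite-dimensional subspace of $\BB$.
\end{itemize}
A set has \emph{dimension at most $t$} if it lies in a countable union of smooth images of manifolds of dimension at most $t$. This bounds its Hausdorff dimension, hence its covering dimension.
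\end{defi}

\begin{lemma}\label{slice}
Fix $E>0$ and countably many sets $S_i\subset\BB\times Y^{(i)}$ of codimension at least $c_i$. Any compact family in $X$ can be moved by an arbitrarily small homotopy into $X_B=X\cap\{b\in B\}$, where $B\subset\BB$ is an affine subspace of finite dimension $d$ such that:
\begin{itemize}
\item[(1)] $B$ meets $\{\int u^2dA<E\}$;
\item[(2)] $X_B$ is an oriented manifold of dimension $M=d+4m-6g$;
\item[(3)] $S_i\cap(B\times Y^{(i)})$ has dimension at most $d+\dim Y^{(i)}-c_i$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1: The map $(b,\lambda)\mapsto(\DD_b\lambda,\Per(\lambda))$ is a submersion along $X$.}
Let $(\varphi,c)$ annihilate the range of its differential, and write $\varphi=\lambda\mu$. Varying $u$ gives $\Re\mu=0$ in the interior of $K$. Variations of $(a,\lambda)$ supported there produce an arbitrary variation $\dot\eta$ of $\eta=\bar\lambda\omega_a\lambda$. As $d\eta=-2\,\Im(\bar\lambda\DD_b\lambda)dA$, we obtain
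\[
-\frac12\int\langle\mu,d\dot\eta\rangle+\sum_l\int\theta_l\wedge\langle c_l,\dot\eta\rangle=0.
\]
Closed forms $\dot\eta$ give $c=0$, and then $\mu$ is constant in the interior of $K$. Since $c=0$, $\varphi$ lies in the cokernel of $L_{b,\varnothing}$. By unique continuation $\varphi=\lambda\mu$ everywhere for this constant $\mu$. But $\varphi$ decays at $p$ while $\lambda$ grows, so $\mu=0$.

\textbf{Step 2: Choice of the slice.}
The differential in $\lambda$ alone is Fredholm. Hence a finite-dimensional space $V_0\subset\BB$ suffices to make the differential onto along our compact family. By the implicit function theorem, every small deformation of the parameters $b$ lifts, modulo $V_0$, to a deformation of the family in $X$. A partition of unity approximates these parameters inside a finite-dimensional space $V\supset V_0$. We can therefore move the family over $B=b_0+V$ for every small $b_0$.

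Countably many neighbourhoods cover $X$ and the $S_i$. In each of them, finitely many vectors of $\BB$ make the relevant differential onto. List all these vectors as $v_1,v_2,\dots$. Take $b_0=\sum t_lv_l$ with $|t_l|\leq\varepsilon_l$, where the $\varepsilon_l$ are so small that the sum is small in $C^\infty$. By the theorems of Sard and Fubini, $B$ is transverse to all these equations for almost every $(t_l)$.

This gives (1), (3) and the dimension in (2). Finally, the differential in $\lambda$ is a finite rank perturbation of $(\DD_b,0)$, and $\DD_b$ is $\HH$-linear. This orients its determinant line, and hence $X_B$.
\end{proof}

\section{Codimension of the degenerate potentials}

\subsection{Case of prescribed zeros}

\begin{prop}\label{corank}
Let $n=m-j\geq0$. The pairs $(b,Z)\in\BB\times Y_j$ for which the cokernel of $L_{b,Z}$ has quaternionic dimension $\beta$ form a set of codimension at least $\beta^2+2n\beta$.
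\end{prop}

\begin{proof}
Near such a pair, the Lyapunov--Schmidt reduction describes this set as the zero set of a map with values in $\mathrm{Hom}(\ker,\mathrm{coker})$. The derivative of this map in the direction $\dot u$ is
\[
(\lambda,\varphi)\longmapsto-\int\dot u\,\Re(\bar\varphi\lambda)\,dA.
\]
Its rank is at least the dimension of the span of the functions $\Re(\bar\varphi\lambda)$ on a small disc in $K\setminus Z$.

Apply Lemma \ref{spinor} (2) at the centre of the disc. The kernel has elements with leading terms $\zeta^o$ for $n+\beta$ distinct orders $o$. The cokernel has elements with leading terms $\zeta^{o'}$ for $\beta$ distinct orders $o'$. Multiplying on the right by $c\in\C$, we obtain all the polynomials $\Re(c\,\zeta^o\bar\zeta^{\,o'})$ as leading terms of functions in the span.

The real dimension of the span of these polynomials is the number of distinct pairs among the $(o,o')$ and the $(o',o)$. This number is at least $2\beta(n+\beta)-\beta^2$.
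\end{proof}

\subsection{Case of the periods}

Let $g\geq1$, and let $\theta$ range over the unit sphere $S^{2g-1}$ of the span of the $\theta_l$. On $\ker L_{b,Z}$ consider the real skew form
\[
\Omega_\theta(\varphi,\lambda)=\Re\int\theta\wedge\bar\varphi\,\omega_a\lambda.
\]
Its radical is a quaternionic subspace.

\begin{prop}\label{radical}
The triples $(b,Z,\theta)$ for which $L_{b,Z}$ is onto and the radical of $\Omega_\theta$ has quaternionic dimension $\rho$ form a set of codimension at least $\rho/2$.
\end{prop}

\begin{proof}
\textbf{Step 1: First variation.}
Let $R\neq0$ be the radical at such a triple. Nearby, the set is defined by the vanishing of a Schur complement, whose derivative is the restriction of $\dot\Omega_\theta$ to $R$.

For $\lambda\in R$, the functional $\Omega_\theta(\cdot,\lambda)$ vanishes on $\ker L_{b,Z}$, so it factors uniquely through $L_{b,Z}$. We obtain $\xi_\lambda$, depending $\HH$-linearly on $\lambda$, such that
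\[
\Omega_\theta(\varphi,\lambda)=\Re\int\bar{\xi_\lambda}\,\DD_b\varphi\,dA\qquad\text{whenever }\varphi|_Z=0.
\]
By \eqref{green}, $\DD_b\xi_\lambda\,dA=-\omega_a\wedge\theta\,\lambda$ outside $Z$. Write $\theta=dt$ on the universal cover of $\Sigma^*\setminus Z$. Then $\lambda^\sharp=\xi_\lambda+t\lambda$ solves $\DD_b\lambda^\sharp=0$ there.

Under a variation $\dot u$, elements of the kernel vary by $\DD_b\dot\lambda=\dot u\lambda$ and $\dot\lambda|_Z=0$. Therefore, for $\varphi,\lambda\in R$,
\[
\dot\Omega_\theta(\varphi,\lambda)=\int\dot u\,F_{\varphi,\lambda}\,dA,\qquad F_{\varphi,\lambda}=\Re\big(\bar{\lambda^\sharp}\varphi-\bar{\varphi^\sharp}\lambda\big).
\]

\textbf{Step 2: Rank of the variation.}
Work on a small disc in $K\setminus Z$. It suffices to find a point at which the functions $F_{\varphi,\lambda}$ have at least $\rho/2$ distinct finite orders of vanishing.

Suppose first that the values $(\varphi,\varphi^\sharp)(x)$, $\varphi\in R$, fill $\HH^2$ at some point $x$. By Lemma \ref{spinor} (2), the pairs $(\lambda,\lambda^\sharp)$ have at least $\rho/2$ distinct orders at $x$. For each $\lambda$, we can choose $\varphi$ so that $F_{\varphi,\lambda}$ has the same order as $(\lambda,\lambda^\sharp)$. This settles the first case.

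Otherwise, shrink the disc so that some $\varphi_0\in R$ has no zeros on it. There is then one $\HH$-valued function $\mu$ with $\lambda^\sharp=\mu\lambda$ for all $\lambda\in R$, and
\[
F_{\varphi,\lambda}=\Re\big(\bar\lambda(\bar\mu-\mu)\varphi\big).
\]
At a point where $\Im\mu\neq0$ we obtain $\rho$ distinct orders.

Such a point exists. If $\mu$ were real, then $\DD_b(\mu\varphi_0)=0$ would give $\omega_a\wedge d\mu=0$, so $\mu$ would be constant. By unique continuation, $\xi_{\varphi_0}+(t-\mu)\varphi_0$ would vanish on the whole cover. Then $t$ would be single-valued on $\Sigma^*\setminus Z$, contradicting $[\theta]\neq0$.
\end{proof}

\begin{lemma}\label{index}
If $c\in\R^{6g}\setminus\{0\}$ and the quadratic form $c\cdot\Per$ has positive index $s$ on an $n$-dimensional quaternionic space $\ker L_{b,Z}$, then some $\Omega_\theta$ has a radical of quaternionic dimension at least $n-2s$.
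\end{lemma}

\begin{proof}
The form is non-positive on a real subspace of codimension $s$. This contains a quaternionic subspace $V$ of quaternionic codimension at most $s$.

Right multiplication of $\lambda$ by a unit quaternion applies the same rotation of $\R^3$ to all its periods. The average of $c\cdot\Per$ over these rotations is zero, so $c\cdot\Per$ vanishes on $V$. Rotations span $\mathrm{End}(\R^3)$, so there is $\theta\in S^{2g-1}$ with $\int\theta\wedge\bar\lambda\omega_a\lambda=0$ for all $\lambda\in V$.

Polarising, $\int\theta\wedge\bar\varphi\omega_a\lambda$ is real for all $\varphi,\lambda\in V$. Being $\HH$-linear in $\lambda$, it is zero. Thus $V$ is isotropic for $\Omega_\theta$, which gives the bound.
\end{proof}

We call $(b,Z)$ \emph{regular} if $L_{b,Z}$ is onto and, when $g\geq1$, every $c\cdot\Per$ with $c\neq0$ has positive index greater than $n/4$ on its kernel. This is an open condition. From now on, Lemma \ref{slice} is applied to all the sets of Propositions \ref{corank} and \ref{radical}. Put
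\[
t_j=d+4m-2j,\qquad e_j=\begin{cases}2(m-j)-3&\text{if }g=0,\\ (m-j)/4-2g+1&\text{if }g\geq1.\end{cases}
\]

\begin{cor}\label{count}
Let $j\leq m-2$. Consider the triples $(b,\lambda,Z)$, where $(b,Z)\in B\times Y_j$ and $\lambda$ is a monic solution vanishing on $Z$.
\begin{itemize}
\item[(1)] The set of all triples has dimension at most $t_j$.
\item[(2)] The non-regular pairs have dimension at most $d+2j-e_j$, and the triples above them have dimension at most $t_j-e_j$.
\end{itemize}
\end{cor}

\begin{proof}
Where $L_{b,Z}$ is onto, the triples form an affine bundle of real rank $4n$, and $d+2j+4n=t_j$. By Lemma \ref{index} and Proposition \ref{radical}, the non-regular pairs in this region have dimension at most $d+2j+(2g-1)-n/4$.

Where the cokernel has dimension $\beta\geq1$, the fibre gains $4\beta$ dimensions and the base loses $\beta^2+2n\beta$. As $n\geq2$, the net loss is at least $2n-3\geq e_j$.
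\end{proof}

\section{Homology of the sublevel sets for an end of high multiplicity}

We write $H_c^*$ for sheaf cohomology with compact supports. On a locally compact separable metrisable space it vanishes, for every sheaf, above the covering dimension. For this and for duality we refer to \cite{bredon}.

\begin{proof}[Proof of Theorem \ref{C}]
\textbf{Step 1: Duality.}
By Lemma \ref{slice}, every class in $H_k(X,X^E)$ comes from some pair $(X_B,X_B^E)$. Let
\[
\Gamma=B\cap\Big\{\int u^2dA\geq E\Big\},\qquad X_\Gamma=X_B\setminus X_B^E.
\]
Poincar\'e--Lefschetz duality gives $H_k(X_B,X_B^E)\simeq H_c^{M-k}(X_\Gamma)$. We show that this group is zero.

The set $B\setminus\Gamma$ is open, convex and non-empty, so $H_c^*(\Gamma)=0$. Let $\pm\Z$ be the sign local system on $Y_j$. By the K\"unneth formula,
\begin{equation}\label{convex}
H_c^*(\Gamma\times Y_j;\pm\Z)=0.
\end{equation}
This is the only property of the level $E$ that we use.

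\textbf{Step 2: Resolution of the zeros.}
Let $A_j$ be the space of triples of Corollary \ref{count}, now for arbitrary $j$, such that $b\in\Gamma$ and $\Per(\lambda)=0$. It is locally compact, by the Fredholm property. The set $X_\Gamma$ is open in $A_0$.

The zeros of a monic solution are isolated and stay away from $p$, locally uniformly. Hence the projections $\varpi_j:A_j\to A_0$ have finite fibres, and $\varpi_1$ is proper.

Let $\mathscr{C}^j=\varpi_{j!}(\pm\Z)$. Its sections are the locally constant alternating functions on the $j$-fold fibre product of $A_1$ over $A_0$, since such functions vanish near the diagonals. The simplicial coboundary gives a sequence
\[
0\to\Z_{X_\Gamma}\to\mathscr{C}^0\to\mathscr{C}^1\to\mathscr{C}^2\to\cdots,
\]
where the first sheaf is extended by zero. It is exact, because the stalk of $\mathscr{C}^*$ at $(b,\lambda)$ is the augmented cochain complex of the simplex spanned by the zeros of $\lambda$.

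Truncate the sequence at $J=m-2$, replacing $\mathscr{C}^J$ by the image $\mathscr{K}$ of $\mathscr{C}^{J-1}$. It now suffices to prove
\begin{equation}\label{goal}
H_c^{M-k-j}(A_j;\pm\Z)=0\quad(0\leq j<J),\qquad H_c^{M-k-J}(A_0;\mathscr{K})=0.
\end{equation}

The stalks of $\mathscr{K}$ vanish outside $\varpi_J(A_J)$, a set of dimension at most $t_J$. Such a sheaf is a filtered union of finite extensions of sheaves extended by zero from locally closed subsets of this set. Hence
\begin{equation}\label{last}
H_c^i(A_0;\mathscr{K})=0\qquad\text{for }i>t_J.
\end{equation}

\textbf{Step 3: Cohomology of $A_j$.}
Say that a space over $Y_j$ is \emph{acyclic above $s$} if $H_c^i(\,\cdot\,;\pm\Z)=0$ for $i>s$. We claim that, for $j<J$,
\begin{equation}\label{claim}
A_j\text{ is acyclic above }s_j=t_j-e_j+1.
\end{equation}
By Corollary \ref{count}, it is enough to treat the part of $A_j$ above the set $G\subset\Gamma\times Y_j$ of regular pairs. By \eqref{convex} and the same corollary, $G$ is acyclic above $d+2j-e_j+1$.

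The monic solutions vanishing on $Z$ form an oriented affine bundle $\widehat{A}\to G$ of rank $4n$. Thus $\widehat{A}$ is acyclic above $s_j$. This proves the claim if $g=0$.

Let $g\geq1$. The product $\widehat{A}\times S^{6g-1}$ is acyclic above $s_j+6g-1$. Split it into
\[
T_+=\{c\cdot\Per(\lambda)>0\},\qquad T_-=\{c\cdot\Per(\lambda)\leq0\}.
\]
A fibre of $T_-\to G\times S^{6g-1}$ is a sublevel set of a quadratic polynomial on $\R^{4n}$ of positive index $s>n/4\geq e_j$. Its projection along a maximal positive subspace has compact convex fibres. So its compactly supported cohomology vanishes above $4n-s$.

By the Leray spectral sequence, $T_-$ is acyclic above $t_j-e_j+6g-1$. The long exact sequence of the splitting shows that $T_+$ is acyclic above $s_j+6g-1$.

Now $T_+$ is a bundle of open hemispheres over $\widehat{A}\cap\{\Per\neq0\}$, so the latter set is acyclic above $s_j$. A last long exact sequence gives the same for $\widehat{A}\cap\{\Per=0\}$. This proves \eqref{claim}.

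\textbf{Step 4: Conclusion.}
We have $t_j=M+6g-2j$. By \eqref{last} and \eqref{claim}, the equalities \eqref{goal} hold provided
\[
k<m-2-6g\qquad\text{and}\qquad k<j+e_j-6g-1\quad(0\leq j\leq m-3).
\]
If $g=0$, the last bound is $2m-j-4\geq m-1$, so $k\leq m-3$ suffices. If $g\geq1$, it is at least $m/4-8g$. In this case $0\leq k<m/4-8g$ also implies the first inequality.
\end{proof}

\section{The fundamental group of the sublevel sets}

To pass from homology to homotopy, we need generators of the fundamental group.

\begin{defi}
A \emph{meridian} in $X_m^E$ is the boundary loop of a smooth family of maps $\vP_y:\Sigma^*\to\R^3$, with $y$ in a closed disc centred at $0\in\R^2$, such that:
\begin{itemize}
\item each $\vP_y$ satisfies \eqref{end} and $W(\vP_y)<E$;
\item each $\vP_y$ is an immersion, except for $y=0$ at one point $x_0$;
\item near $x_0$ we have $d\vP_y=\bar{\lambda_y}\,\omega_{a_y}\lambda_y$ with $\DD_{b_y}\lambda_y=0$, and $(y,x)\mapsto\lambda_y(x)\in\HH$ has a non-degenerate zero at $(0,x_0)$.
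\end{itemize}
\end{defi}

\begin{prop}\label{meridians}
Let $m\geq5$ if $g=0$, and $m\geq32g+9$ if $g\geq1$. Then the fundamental group of each component of $X_m^E$ is normally generated by meridians.
\end{prop}

\begin{proof}
Move a given loop into $X_B^E$ by Lemma \ref{slice}. Call $b\in B$ \emph{good} if $(b,\varnothing)$ is regular and $L_{b,Z}$ is onto whenever $|Z|\leq2$.

We have $e_0\geq6g+3$ and $2m-7\geq6g+3$. By Proposition \ref{corank} and Corollary \ref{count}, the parameters which are not good have dimension at most $d-3$. Their preimage in $X_B$ has dimension at most $M-3$. By general position, we may assume that the loop is smooth and that its parameters bound a smooth disc $\{b_y\}$ of good parameters in the convex set $\{\int u^2dA<E\}$.

The monic solutions form an affine bundle over this disc, and the loop is a section over the boundary. It extends to a continuous section $\lambda_y$ with $\Per(\lambda_y)=0$. This is clear if $g=0$. If $g\geq1$ it follows from Lemma \ref{quadrics} of the Appendix, since the positive indices are at least $8g+3\geq6g+5$.

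Using a partition of unity in $y$, choose closed real forms $\theta'_{l,y}$ depending smoothly on $y$, such that $\int\theta_i\wedge\theta'_{l,y}=\delta_{il}$. We can take them supported in a compact set of pairs $(y,x)$ on which $x$ is interior to $K$ and $\lambda_y(x)\neq0$.

Approximate $\lambda$ by a generic smooth section $\lambda'$ with the same boundary values. Evaluation at any one or two points is onto. Hence $(y,x)\mapsto\lambda'_y(x)$ has finitely many zeros, all non-degenerate, at distinct values of $y$. Define
\[
d\vP_y=\bar{\lambda'_y}\,\omega_{a_y}\lambda'_y-\sum_l\theta'_{l,y}\,\Per_l(\lambda'_y).
\]
This form is exact. The correction is arbitrarily small and vanishes near the zeros of $\lambda'$. So $W(\vP_y)<E$, and $\vP_y$ fails to be an immersion only at these zeros. The loop is therefore a product of conjugates of the small circles around the singular values of $y$.
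\end{proof}

\section{Closing the end}

\subsection{Insertions}

In this section $C$ denotes universal constants, and similarities preserve orientation. The \emph{cost} of a deformation is the largest increase of $W$ along it.

Let $\LL(\Sigma)$ be the space of immersions $\Sigma^*\to\R^3$ equal to the plane $\qj z$ for large $|z|$. Families in $\LL(\Sigma)$ are compact and agree with $\qj z$ outside a common compact set. For $\Sigma=S^2$ we take $\Sigma^*=\C$. We use two elementary operations.

\emph{Flattening.} At arbitrarily small cost, a compact family of immersions can be deformed to take the form $S(\qj\zeta)$ near the centre of a chart $\zeta$, with $S$ a continuous family of similarities. First reparametrise, using the polar decomposition, to make the differential at $0$ conformal. Then interpolate with the $1$-jet on $|\zeta|\leq\delta$, which costs $O(\delta^2)$. Members which already have this form on a fixed disc do not change.

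\emph{Insertion.} Suppose $\vP=S(\qj\zeta)$ on a disc, and let $\vX\in\LL(S^2)$. For small $\delta$ we may replace $\vP$ on this disc by $S(\delta\,\vX(\zeta/\delta))$. The energies add. We write $\vP*\vX$ for an insertion far out in the flat end of $\vP\in\LL(\Sigma)$. By flattening along a path of charts, an insertion can be slid along the surface at arbitrarily small cost.

Fix a loop $\ell:\R/\Z\to\LL(S^2)$ generating the fundamental group. By Theorem \ref{SH}, $\vP*\ell$ generates $\pi_1(\LL(\Sigma),\vP)=\Z$. Fix also a homotopy from the loop $t\mapsto\ell(-t)*\ell(t)$ to the constant loop at the plane. It allows us to cancel two opposite insertions at cost $C$.

\subsection{Opening and closing an end of multiplicity $2m+1$}

Consider a family in $\LL(\Sigma)$ which equals $\qj z$ for $|z|\geq r/2$. The spinor $1+\varepsilon z^m\qj$ defines the Enneper surface
\[
\vec{P}_\varepsilon(z)=\qj z+\frac{2\varepsilon}{m+1}\,\qi\,\Im(z^{m+1})+\vec{P}_\infty(z),\qquad \vec{P}_\infty(z)=\frac{\varepsilon^2}{2m+1}\,\qj\,\bar{z}^{\,2m+1},
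\]
where $\Im(z^{m+1})\in\R$. Interpolate from $\qj z$ to $\vec{P}_\varepsilon$ on $r/2\leq|z|\leq r$. For small $\varepsilon$ this gives a map $\sigma$ into $X_m$, with $q=\varepsilon\qj$, such that $W(\sigma\vP)\leq W(\vP)+1$.

To return to $\LL(\Sigma)$, we use a fixed \emph{neck}. This is an immersion of $\{0<|w|\leq1\}$ which equals $\qj w$ near $|w|=1$ and is similar to $\qj w^{-1}$ near $0$. Two parallel planes joined by a tube give one.

Invert $\vec{P}_1$ about a point outside its image. The result is a sphere with one branch point, of multiplicity $2m+1$, and of energy $4\pi(2m+1)$. Near the branch point, interpolate with the leading homogeneous term, at arbitrarily small cost. Flatten the opposite pole and attach the neck there. After a similarity and a rescaling of the coordinate centred at the branch point, we obtain an immersion $\vec{c}_m$ of $\C\setminus\{0\}$ such that:
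\begin{itemize}
\item $\vec{c}_m=\vec{P}_\infty$ for $|z|\leq3$, and $\vec{c}_m$ is similar to $\qj z$ near infinity;
\item $W(\vec{c}_m)\leq8\pi m+C$.
\end{itemize}

On a compact family of maps satisfying \eqref{end}, $R^{-2m-1}\vP(Rz)$ converges smoothly to $\vec{P}_\infty$ on annuli as $R\to\infty$. For large $R$, interpolate on $R\leq|z|\leq2R$ from $\vP$ to $R^{2m+1}\vec{c}_m(z/R)$. Then apply the similarity which makes the end equal to $\qj z$. This defines $\tau\vP$, with
\begin{equation}\label{tau}
W(\tau\vP)\leq W(\vP)+8\pi m+C.
\end{equation}
Set $\vX_m=\tau\sigma(\qj z)\in\LL(S^2)$.

\begin{lemma}\label{return}
If $\vX_m$ is joined to the plane in $\LL(S^2)$ by a path of energy at most $\Lambda$, then on the given family the identity is homotopic to $\tau\sigma$ at cost at most $\Lambda+1$.
\end{lemma}

\begin{proof}
The immersion $\tau\sigma\vP$ is obtained from $\vX_m$ by replacing its flat disc $|z|\leq r/2$ by a similar copy of $\vP$.

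Flatten the given path $\vX^s$ at $0$, keeping its endpoints. Replace it by $\kappa\,\vX^s(z/\kappa)$, with $\kappa$ so large that all its members are flat on $|z|\leq r/2$. Precede it by the rescaling of $\vX_m$ from $1$ to $\kappa$. Along the resulting path, replace the flat disc by the corresponding similar copy of $\vP$. This joins $\tau\sigma\vP$ to $\vP$.
\end{proof}

\begin{lemma}\label{model}
If $\mu$ is a meridian in $X_m^E$ and $R$ is large, then $\tau\mu$ is freely homotopic, with energy less than $E+8\pi m+C$, to a loop $t\mapsto\vP*\ell(\iota t)$, where $\vP$ is fixed and $\iota\in\Z$.
\end{lemma}

\begin{proof}
Apply $\tau$ to the whole disc defining $\mu$, and call the result $\vP_y$ again. We may shrink the disc freely. Use a conformal chart $\zeta$ for $\omega_{a_0}$ centred at $x_0$, and $\nu$ as in Lemma \ref{spinor}. After a fixed similarity,
\[
\nu\lambda_y=\zeta+l(y)+v(y)\qj+O(|\zeta|^2+|y|^2),
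\]
where $l,v:\R^2\to\C$ are linear. Non-degeneracy means that $v$ is invertible. Remove $l$ by reparametrisations supported near $x_0$, and take $v$ as parameter. Then
\[
\vec{F}_v^\delta(\zeta)=\delta^{-3}\big(\vP_{\delta v}(\delta\zeta)-\vP_{\delta v}(0)\big)\xrightarrow[\delta\to0]{}\ve_v(\zeta),\qquad d\ve_v=\bar{(\zeta+v\qj)}\,\qj\,d\zeta\,(\zeta+v\qj),
\]
smoothly on compact sets and uniformly for $|v|\leq1$. Here $\ve_0=\qj\zeta^3/3$, the difference $\ve_v-\ve_0$ is a polynomial of degree at most two, and $\ve_v$ is an immersion for $v\neq0$.

Fix a cut-off function $\chi$, dilated so that it equals $1$ on $|\zeta|\leq R_0$ and $0$ on $|\zeta|\geq2R_0$. For a large universal $R_0$, the maps $\ve_{sv}+\chi(\ve_v-\ve_{sv})$, with $|v|=1$ and $0\leq s\leq1$, are immersions of energy at most $C$. Hence, for small $\delta$,
\[
\vP_{s\delta v}(\zeta)+\delta^3\big(\chi\,(\vec{F}_v^\delta-\vec{F}_{sv}^\delta)\big)(\zeta/\delta),\qquad |v|=1,
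\]
is a homotopy of loops of immersions satisfying the required energy bound. At $s=1$ it is the meridian. At $s=0$ it is independent of $v$ outside $|\zeta|\leq2R_0\delta$.

After a further small interpolation, the loop is independent of $v$ outside $|\zeta|\leq3R_0\delta$. Inside this disc it is a rescaled copy of the universal loop $v\mapsto\ve_0+\chi(\ve_v-\ve_0)$. By Theorem \ref{SH}, one fixed homotopy, constant near the boundary, turns this loop into the insertion of a power of $\ell$ in a fixed disc. Finally, slide the insertion to the flat end.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

We may assume $k\geq2$. Take $m=k+3$ if $g=0$, and $m=4k+32g+1$ if $g\geq1$. We first prove the statement for $\LL=\LL(\Sigma)$, with error $8\pi m+C$. Recall that a map of a CW pair which is homotopic, through maps of pairs, to a map into the subspace is also homotopic to such a map relative to the subcomplex.

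\textbf{Step 1: A $k$-connected pair.}
Let $f:(P,Q)\to(\LL,\LL^E)$. Then $\sigma f$ maps into $(X_m,X_m^{E+1})$. Let $(U,V)$ be the geometric realisation of the singular complex of this pair. Up to a homotopy of pairs, $\sigma f$ lifts to $f_0:(P,Q)\to(U,V)$.

Each component of $X_m$ has fundamental group $\Z$. Indeed, by Theorem \ref{SH}, restriction to $\{|z|\geq r\}$ is a fibration whose fibres have this property. Up to translations, its base is contracted by $\lambda\mapsto R^{-m}\lambda(Rz)$, $1\leq R\leq\infty$.

By Theorem \ref{C}, $H_i(U,V)=0$ for $i\leq k$. So $V\to U$ is bijective on components and, as $\Z$ is abelian, onto on fundamental groups. Attach a $2$-cell to both spaces along each meridian in $V$, and call the result $(U',V')$. By Proposition \ref{meridians}, all components of $U'$ and $V'$ are simply connected. The relative homology is unchanged, so $(U',V')$ is $k$-connected by the Hurewicz theorem.

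There is therefore a homotopy $f_s:P\to U'$, relative to $Q$, with $f_1(P)\subset V'$. Its image lies in a finite subcomplex $T\subset U'$.

\textbf{Step 2: Realisation by immersions.}
Choose $R$ so large that $\tau$ is defined on $T\cap U$, on the homotopy from $\sigma f$ to $f_0$, and on the finitely many meridian discs involved. Choose $\Theta:T\cap U\to\R/\Z$ representing the pull-back by $\tau$ of the class in $H^1(\LL;\Z)$ which equals $1$ on the loops $\vP*\ell$. Define
\[
\vec{\Psi}(x)=\tau(x)*\ell(-\Theta(x)),\qquad x\in T\cap U.
\]
On a meridian, $\Theta$ has the degree $\iota$ of Lemma \ref{model}. The image of this meridian under $\vec\Psi$ is thus homotopic to $t\mapsto\vP*\ell(\iota t)*\ell(-\iota t)$, which contracts at cost $C$. So $\vec\Psi$ extends over the added $2$-cells of $T$, with
\[
W(\vec\Psi)<E+8\pi m+C\quad\text{on }T\cap V'.
\]
Consider the homotopy
\[
x\longmapsto\vec\Psi(f_s(x))*\ell\big(\Theta(f_0(x))\big),\qquad x\in P.
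\]
Its energy is less than $E+8\pi m+C$ on $Q$ for all $s$, and on all of $P$ for $s=1$. At $s=0$ the two insertions are opposite, and cancelling them leaves $\tau f_0$. Hence $\tau\sigma f$, as a map into $(\LL,\LL^{E+8\pi m+C})$, is homotopic to a map into the sublevel set.

\textbf{Step 3: Return from $\tau\sigma f$ to $f$.}
By Lemma \ref{return}, it remains to join $\vX_m$ to the plane with energy at most $8\pi m+C$.

First let $m=5$. The immersion $\vX_5$ depends only on $r$, $\varepsilon$ and $R$. These can be varied continuously, keeping $\varepsilon$ small and $R$ large. So every $\vX_5$ is joined to one fixed such immersion with energy at most $C$. That immersion is joined to the plane by Theorem \ref{SH}. This completes the proof for $\LL(S^2)$ and $k\leq2$.

For general $m$, take any path from $\vX_m$ to the plane. Its endpoints have energy at most $8\pi m+C$ by \eqref{tau}. The case just proved, applied to this path relative to its endpoints, gives the required bound. The statement for $\LL(\Sigma)$ follows.

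\textbf{Step 4: Closed surfaces.}
Let $f:(P,Q)\to(\Imm,\Imm^E)$. After flattening at $p$, we can write $f(x)=S_x\circ\vP_x$, where $S_x$ is a similarity and $\vP_x=\qj w$ near $p$. As $W$ is invariant under similarities, it suffices to deform the family $\vP_x$.

Replace a small flat disc around $p$ by a copy of the neck. Up to a fixed similarity, this gives a map into $(\LL,\LL^{E+C})$. Deform it as in Steps 1 to 3. Along the whole deformation, close the flat end by a sufficiently large copy of a fixed cap, at cost $C$.

The initial family of this closed deformation is $\vP_x$, with a flat disc replaced by the neck, a flat annulus and the cap. Shortening the annulus does not change the energy, and makes this piece similar to one universal immersed disc. By Theorem \ref{SH}, a fixed regular homotopy, constant near the boundary, turns it into the flat disc.

Thus $f$ is homotopic, as a map into $(\Imm,\Imm^{E+8\pi m+C})$, to a map into the sublevel set. Substituting the value of $m$ proves Theorem \ref{A}. \qed

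\section{Appendix}

The following lemma is proved by an iteration in the manner of Nash.

\begin{lemma}\label{quadrics}
Let $\mathscr{A}$ be a real affine bundle of finite rank over the closed disc $D$. Let $\Pi:\mathscr{A}\to\R^s$ be continuous and polynomial of degree two on the fibres, with quadratic part $\Pi_2$. Assume that $c\cdot\Pi_2$ has positive index at least $s+5$ on every fibre, for every $c\neq0$. Then each continuous section over $\partial D$ with $\Pi=0$ extends to a continuous section over $D$ with $\Pi=0$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Positive subbundles.}
Consider a continuous family of quadratic forms of positive index at least $3$ on a Euclidean vector bundle over a surface. We claim that it is positive on some continuous section.

Let $A^+$ be the positive part of the associated symmetric operator. It is continuous and has rank at least $3$. A map from a disc to $\R^3$ can be perturbed to avoid $0$. Hence the sections $\xi$ with $A^+\xi\neq0$ on a given small closed disc form an open dense set. By Baire's theorem some $A^+\xi$ has no zeros, and it is the required section.

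Taking orthogonal complements for the form and repeating, we see that a family of positive index at least $i$ has a positive subbundle of rank $i-2$.

\textbf{Step 2: Iteration.}
Fix a Euclidean structure. By compactness there are $\delta,\Lambda>0$ such that $|\Pi_2|\leq\Lambda$ on unit vectors, and $c\cdot\Pi_2-\delta|\cdot|^2$ has positive index at least $s+5$ for all unit $c$.

Let $\lambda$ be any continuous extension of the boundary section, and put $v=\Pi(\lambda)$. Over the open set $\{v\neq0\}$, take $c=-v/|v|$. Step 1 gives a subbundle of rank $s+3$ on which $c\cdot\Pi_2\geq\delta|\cdot|^2$.

For any $\varepsilon>0$, the form $\varepsilon^2|v||\xi|^2-|d\Pi_\lambda(\xi)|^2$ has positive index at least $3$ on this subbundle. So the subbundle has a unit section $\xi$ with $|d\Pi_\lambda(\xi)|\leq\varepsilon|v|^{1/2}$.

Set $\lambda'=\lambda+t|v|^{1/2}\xi$, and $\lambda'=\lambda$ where $v=0$. This section is continuous, and
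\[
|\Pi(\lambda')|\leq\Big(\sqrt{1-2\delta t^2+\Lambda^2t^4}+t\varepsilon\Big)|v|.
\]
Choose $t$, and then $\varepsilon$, so that the factor is less than $1$. These choices do not depend on $\lambda$. Iterating, the errors and the corrections decay geometrically. The sections converge uniformly to a solution with the given boundary values.
\end{proof}

\end{document}
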